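\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{col}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ga}{\gamma}
\newcommand{\be}{\beta}
\newcommand{\vep}{\varepsilon}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\sm}{\mathsf m}
\newcommand{\step}[1]{\smallskip\noindent\underline{\it #1}}

\begin{document}

\title[Uniform moments and sharp relaxation for soft potentials]{Uniform moments and sharp relaxation rates for the homogeneous non-cutoff Boltzmann equation with soft potentials and large data}
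\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of the spatially homogeneous non-cutoff Boltzmann equation for all soft potentials $-4<\gamma<0$, $0<s<1$, and all data of finite energy and entropy. Polynomial moments, and exponential moments up to Gaussian order, are propagated {\it uniformly in time}. The relative entropy always tends to zero, and we obtain {\it sharp rates}. For doubling tails it is comparable to the energy initially located in $|v|\ge t^{1/|\gamma|}$. For tails $e^{-a|v|^\beta}$ with $\beta<2$ it decays like $\exp(-ct^\varrho)$, where $\varrho=\min\{1,\beta/(\beta-\gamma-\beta s)\}$. The proof combines the gain $k^s$ in the damping of the $k$-th moment with weights that run backward in time and with the entropy production.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
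This paper describes the long-time behavior of large solutions to the spatially homogeneous Boltzmann equation with soft potentials. No smallness, smoothness or pointwise lower bound is imposed on the initial datum. The equation is
\begin{equation}\label{eq}
\partial_tf=Q(f,f),\qquad Q(f,f)(v)=\int_{\R^3}\int_{\mathbb S^2}B(v-v_*,\sigma)(f'f'_*-ff_*)\,d\sigma dv_*,
\end{equation}
where $f(t,v)\ge0$ is the density of particles with velocity $v\in\R^3$ at time $t$. Our conventions for $Q$ are the following.
\begin{enumerate}
\item The symbols $f,f_*,f',f'_*$ denote the values of $f$ at $v,v_*,v',v'_*$, where
\[
v'=\frac{v+v_*}2+\frac{|z|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|z|}2\sigma,\qquad z:=v-v_* .
\]
\item The deviation angle $\theta$ is the angle between $z$ and $\sigma$.
\item The kernel satisfies three assumptions.
\begin{itemize}
\item[$\mathbf{(A1)}$] $B=|z|^\ga b(\cos\theta)$, and, after the usual symmetrization, $b=0$ for $\theta>\pi/2$.
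\item[$\mathbf{(A2)}$] $\mathcal K\theta^{-1-2s}\le\sin\theta\,b(\cos\theta)\le\mathcal K^{-1}\theta^{-1-2s}$ on $(0,\pi/2]$, for some $\mathcal K>0$.
\item[$\mathbf{(A3)}$] $-4<\ga<0$ and $0<s<1$.
\end{itemize}
\end{enumerate}

\begin{rmk}
A repulsive force $r^{-p}$ gives $\ga=\frac{p-5}{p-1}$ and $s=\frac1{p-1}$. Thus all soft inverse power laws, $2<p<5$, are covered. This includes the very soft range $\ga+2s<0$, which is $p<3$.
\end{rmk}

\subsection{Basic properties and weak solutions}\ \par
\noindent$\bullet$ {\bf Conserved quantities.} We normalize mass, momentum and energy by
\begin{equation}\label{norm}
\int f\,dv=1,\qquad\int fv\,dv=0,\qquad\int f|v|^2dv=3 .
\end{equation}
The corresponding equilibrium is $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$.

\smallskip\noindent$\bullet$ {\bf Entropy.} The relative entropy and the entropy production are
\[
H(f)=\int\Big(f\log\frac f\mu-f+\mu\Big)dv,\qquad
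D(f)=\frac14\int B\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,d\sigma dv_*dv .
\]
We fix $H_0>0$, arbitrarily large, and denote by $\cF$ the set of $f\ge0$ satisfying \eqref{norm} and $H(f)\le H_0$. Since $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$,
\begin{equation}\label{Dsq}
D(f)\ge\int B\big(\sqrt{f'f'_*}-\sqrt{ff_*}\big)^2d\sigma dv_*dv .
\end{equation}

\noindent$\bullet$ {\bf Weak formulation.} Following Villani \cite{V1}, we set
\[
\cQ(f,\varphi)=\frac14\int B\,(ff_*-f'f'_*)\,\Delta\varphi\,d\sigma dv_*dv,\qquad
\Delta\varphi=\varphi(v')+\varphi(v'_*)-\varphi(v)-\varphi(v_*).
\]
This converges absolutely if $\varphi\in C^2_c$ and $D(f)<\infty$; see \eqref{Delta} and \eqref{CS}.

\begin{defi}\label{def}
An H-solution is a map $f:[0,\infty)\to\cF$, weakly continuous in $L^1$, such that
\begin{equation}\label{ent}
H(f(t_2))+\int_{t_1}^{t_2}D(f(t))\,dt\le H(f(t_1))\qquad\text{for all }t_2\ge t_1
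\end{equation}
holds for $t_1=0$ and for almost every $t_1>0$, and such that $\int f(T)\varphi=\int f(0)\varphi+\int_0^T\cQ(f(t),\varphi)dt$ for all $T>0$ and $\varphi\in C_c^2(\R^3)$.
\end{defi}
In \cite{V1,CCL} the inequality \eqref{ent} is required only for $t_1=0$. We prove in the appendix that solutions in the present sense exist for every datum in $\cF$.

\subsection{Short review of earlier work}\ \par
\noindent$\bullet$ {\it Existence and regularity.} Global weak solutions for very soft potentials were constructed in \cite{V1}, and the smoothing contained in $D$ was identified in \cite{L,ADVW}. Imbert, Silvestre and Villani \cite{ISV} proved that the Fisher information decreases for a class of kernels containing the inverse power laws. They deduced global smooth solutions for bounded, sufficiently decaying data. See \cite{V2,V4} for surveys.

\smallskip\noindent$\bullet$ {\it Moments and relaxation for large data.} The Povzner inequality for soft potentials gives bounds on moments which grow with time. Toscani and Villani \cite{TV} showed that entropy inequalities can overcome slowly growing bounds; see also \cite{V3}. Desvillettes and Mouhot \cite{DM} used the resulting convergence to recover uniform bounds for mollified cutoff kernels, and they point out that their analysis does not reach very soft potentials.

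For $-4\le\ga<0$, Carlen, Carvalho and Lu \cite{CCL} proved that moments grow at most linearly. They obtained time-averaged convergence in $L^1$ when a moment of order greater than $2+|\ga|$ is finite. They also bounded the distance to equilibrium from below by the initial energy tail, and proved algebraic upper bounds for cutoff kernels with $\ga\ge-1$.

When $\ga+2s\ge0$, pointwise polynomial bounds of high order are uniform in time for classical solutions \cite{IMS}. The work closest to ours is that of He and Ji \cite{HJ}, in the same range. They proved uniform propagation of $L^1_k$ for $k$ above a threshold, together with $H(f(t))\lesssim t^{-(k-K-2)/(2+|\ga|)}$ for a constant $K>2$. They also proved uniform propagation of Gaussian moments, with a stretched exponential rate of order $2/(4+|\ga|)$. They ask whether their algebraic estimates are sharp, and conjecture that $t^{-k/|\ga|}$ is the sharp $L^1$ rate for data in $L^1_k$. Related results for the Landau equation are in \cite{CDH}.

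\smallskip\noindent$\bullet$ {\it Sharp rates near equilibrium.} Cao, He and Ji \cite{CHJ} treated the inhomogeneous equation with $\ga+2s>-1$, for data close to $\mu$ in a weighted Sobolev space. Their key observation is that the $k$-th moment is damped with a coefficient of size $k^s$; see also \cite{HJZ,F,HJ}. The weight $e^{a\vv^\be}$ is therefore damped at the rate $\vv^{\ga+\be s}$. They absorb the lower order terms by a second functional, built from the linearized semigroup as in \cite{GMM}. This gives the exponent $\varrho$ in \eqref{exprate} below, whose sharpness they support by a toy model.

\smallskip
We carry this mechanism far from equilibrium and answer three questions in the whole range $\mathbf{(A3)}$:
\begin{enumerate}
\item Are polynomial and exponential moments bounded uniformly in time?
\item Does every solution of finite energy and entropy converge to $\mu$, or can energy escape to infinity as $t\to\infty$?
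\item How exactly does the rate depend on the tail of the datum?
\end{enumerate}

\subsection{Notation}
We write $\vv=(1+|v|^2)^{1/2}$, $\|f\|_{L^p_k}=\|\vv^kf\|_{L^p}$ and $E=\vv^2$, with the obvious meaning for $E_*,E',E'_*$. Thus $\int fE=4$ on $\cF$. A {\it weight} is a function $\phi(E)$, which we also regard as a function of $v$. On functions of one real variable, primes denote derivatives. Constants $c,C>0$ may change from line to line; $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. We abbreviate $H(f),D(f)$ to $H,D$. For integers $n\ge4$ and $\rho>0$ we put
\[
\chi_n(x)=\frac{x^n}{1+x^n},\qquad\phi_{n,\rho}(E)=E\,\chi_n(E/\rho).
\]
Note that $\frac12\min\{1,x\}^n\le\chi_n(x)\le\min\{1,x\}^n$, that $x\chi_n'=n\chi_n(1-\chi_n)$, and that $\chi_n(Ax)\le A^n\chi_n(x)$ for $A\ge1$.

\subsection{Energy tail and main results}
\begin{defi}
The energy tail of $f_0$ is $\cT(R)=\int_{\vv\ge R}\vv^2f_0\,dv$. It is called doubling if $\cT(R)\le A\,\cT(2R)$ for some $A$ and all $R>0$.
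\end{defi}

\begin{thm}[{\bf Uniform moments and sharp rates}]\label{main}
Assume $\mathbf{(A1)}$--$\mathbf{(A3)}$ and let $f_0\in\cF$. There is an H-solution of \eqref{eq} with $f(0)=f_0$, and every such solution has the following properties.
\begin{enumerate}
\item[(i)] {\bf (Finite energy and polynomial moments).}
\begin{itemize}
\item[(1)] For every $k>2$, $\ \sup_{t\ge0}\|f(t)\|_{L^1_k}\le C_{B,H_0,k}\|f_0\|_{L^1_k}$.
\item[(2)] For every $N>0$ and $t\ge0$,
\begin{equation}\label{algrate}
H(f(t))\le C_{B,H_0,N}\int_{\R^3}\frac{\vv^2f_0(v)}{(1+t\vv^\ga)^N}\,dv .
\end{equation}
In particular $H(f(t))\to0$ always, and $H(f(t))\lesssim t^{-(k-2)/|\ga|}$ if $f_0\in L^1_k$.
\item[(3)] If $\cT$ is doubling, then for all large $t$,
\begin{equation}\label{twosided}
H(f(t))\sim\cT(t^{1/|\ga|}),\qquad\|f(t)-\mu\|_{L^1}\gtrsim\frac{\cT(t^{1/|\ga|})}{\log t}.
\end{equation}
\end{itemize}
\item[(ii)] {\bf (Exponential moments).} Suppose that $\int f_0e^{a_0\vv^\be}dv\le A_0$ with $a_0>0$ and $\be\in(0,2]$. In {\rm(1)} and {\rm(2)} the constants depend only on $B,H_0,\be,a_0,A_0$.
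\begin{itemize}
\item[(1)] There is $a>0$ such that $\sup_{t\ge0}\int f(t)e^{a\vv^\be}dv\le C$.
\item[(2)] If $\be<2$, then
\begin{equation}\label{exprate}
H(f(t))\le Ce^{-ct^\varrho},\qquad\varrho=\min\Big\{1,\frac{\be}{\be-(\ga+\be s)}\Big\}.
\end{equation}
\item[(3)] Let $\be<2$ and $\ga+\be s\le0$. If $\int_{\vv\ge R}f_0\,dv\ge e^{-AR^\be}$ for some $A>0$ and all large $R$, then $\|f(t)-\mu\|_{L^1}\ge e^{-Ct^\varrho}$ for all large $t$.
\end{itemize}
\end{enumerate}
\end{thm}

\begin{rmk}
The moment bounds and the lower bounds use \eqref{ent} only for $t_1=0$. The proof of {\rm(i)(1)} uses only $b\ge c>0$ on $(0,\pi/2]$ and $\int b\,\theta^2d\sigma<\infty$, so it also covers cutoff kernels bounded from below.
\end{rmk}

\subsubsection{Comment on the uniform moments}
We reverse the order of \cite{DM,HJ}: the uniform bounds come first, without any information on convergence. To estimate a moment at time $T$, we damp the weight below an energy $\rho(t)\approx(T-t)^{2/|\ga|}$, which {\it decreases} in time. Collisions pay for the time derivative of the weight. The constant source in the Povzner inequality, which causes the linear growth, is replaced by an integrable power of $\rho(t)$. Comparable devices appear in probability \cite{PR,DFG}. Small relative velocities are handled by the entropy production, as in \cite{V1,CCL}.

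\subsubsection{Comment on the exponential rates}
The gain $k^s$ of \cite{CHJ} takes a pointwise form here. A log-concave weight $\phi$ is damped at the rate $E^{\ga/2}P^s$, where $P=E\phi'/\phi$ is its local degree (Theorem \ref{povzner}). As in \cite{CHJ}, a second functional must absorb the remainder. Far from equilibrium we use the entropy for this purpose.

The difficulty is that moments are linear in $f$, while $D$ vanishes quadratically at $\mu$. We therefore use a weight which decreases faster than $\mu^{-1}$ as $E$ falls below a level $\tau(t)\approx t^\varrho$. Up to a term of size about $e^{-\tau/2}$, the remainder is then quadratic in $\sqrt f-\sqrt\mu$.

\subsubsection{Comment on the sharpness}
Recall Pinsker's inequality $\|f-\mu\|_{L^1}^2\le2H(f)$.

\noindent$\bullet$ \underline{\it Polynomial tails.} If $f_0\sim|v|^{-k-3}(\log|v|)^{-2}$ at infinity, then $f_0\in L^1_k$ and $\cT(R)\sim R^{2-k}(\log R)^{-2}$. By \eqref{twosided}, the exponent $(k-2)/|\ga|$ for the entropy is optimal. Moreover, the $L^1$ rate $t^{-k/|\ga|}$ conjectured in \cite{HJ} fails for these data. The reason is that the energy held in the tail is missing from the bulk.

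\noindent$\bullet$ \underline{\it Exponential tails.} For $\be<2$, a moment of order $\be$ guarantees exponential convergence if and only if $\ga+\be s\ge0$. In particular, when $\ga+2s>0$, all data in $\cF$ with a Gaussian moment converge exponentially fast.

\noindent$\bullet$ \underline{\it What is not proved.} If $\be=2$ and $\ga+2s\le0$, we obtain every exponent below $2/(2-\ga-2s)$, but not the endpoint. The algebraic rate is identified for the entropy; in $L^1$ our upper and lower bounds differ. The constants in \eqref{algrate} and \eqref{exprate} involve one compactness argument.

\subsection{Plan of the paper}
Section 2 contains the weighted bounds for $Q$ and the lower bounds for $D$. Section 3 proves the estimates of Theorem \ref{main}. Section 4 collects the quoted results, a compactness lemma and the existence proof; it does not depend on Sections 2.2, 2.3 or 3.

\section{Analysis of the collision operator and of the entropy production}

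\subsection{Two preparatory lemmas}
Let $\xi=\sin^2(\theta/2)\in(0,\frac12]$ and let $\alpha$ be the azimuth of $\sigma$ around $z$. Then $b\,d\sigma=\nu(d\xi)\frac{d\alpha}{2\pi}$ with $\nu(d\xi)\sim\xi^{-1-s}d\xi$. The gain $k^s$ comes from
\begin{equation}\label{ks}
\int\min\{1,k\xi\}\,\nu(d\xi)\sim k^s\qquad(k\ge1).
\end{equation}
A long bar denotes the average in $\alpha$. We set $\cA\varphi(v,v_*)=\int\overline{\Delta\varphi}\,\nu(d\xi)$, which is symmetric in $v,v_*$.

\begin{lem}\label{geom}
For a suitable origin of $\alpha$, we have $E'=E+Y$ and $E'_*=E_*-Y$, where
\begin{equation}\label{Y}
Y=-\xi(E-E_*)+\sin\theta\,|v\times v_*|\cos\alpha,\qquad\sin^2\theta\,|v\times v_*|^2\le4\xi EE_* .
\end{equation}
Let $[\varphi]$ be the supremum of $|\nabla^2\varphi|$ over the ball with diameter $[v,v_*]$. Points $w$ of this ball satisfy $\langle w\rangle^2\le E+E_*$, and
\begin{equation}\label{Delta}
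|\Delta\varphi|\le\sqrt\xi\,\min\big\{|z|^2[\varphi],\,2|z|\|\nabla\varphi\|_{L^\infty}\big\},\qquad|\overline{\Delta\varphi}|\le2\xi|z|^2[\varphi].
\end{equation}
Finally,
\begin{equation}\label{sep}
E_*\le E/25\quad\Longrightarrow\quad1<\tfrac34\sqrt E\le|z|\le2\sqrt E .
\end{equation}
\end{lem}
\begin{proof}
Expand $|v'|^2=\frac12(|v|^2+|v_*|^2)+\frac12|z|(v+v_*)\cdot\sigma$ along $z$ and $z^\perp$ to get \eqref{Y}. On the ball, $|w|\le\frac12(|v+v_*|+|z|)\le(|v|^2+|v_*|^2)^{1/2}$. The four velocities form a rectangle with sides $\sqrt\xi|z|$ and $\sqrt{1-\xi}|z|$, and $\Delta\varphi$ is a mixed second difference on it. This gives the first bound in \eqref{Delta}. The second follows from Taylor's formula at $v$ and $v_*$, since $v'-v=v_*-v'_*$ has average $-\xi z$. For \eqref{sep}, note that $E\ge25$, so $|v|^2\ge\frac{24}{25}E$, while $|v_*|\le\frac15\sqrt E$.
\end{proof}

Let $\Gamma\ge0$ be invariant under the pre-post collisional change of variables. By \eqref{Dsq} and the Cauchy--Schwarz inequality,
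\begin{equation}\label{CS}
\int B\,|ff_*-f'f'_*|\,\Gamma\le2D^{1/2}\Big(\int B\,ff_*\Gamma^2\Big)^{1/2}.
\end{equation}
From now on $q_0=4/(\ga+4)>1$ and $q=4q_0+4$.

\begin{lem}\label{split}
Let $f$ be an H-solution. Let $\phi$ and $\cO\subset\R^6$ be of one of two types:
\begin{itemize}
\item[(a)] $\phi=\phi_{n,\rho}$ with $\rho\ge1$, and $\cO=\{E_*\le E,\ |z|>1\}$;
\item[(b)] $\phi\in C^2[1,\infty)$ is positive and nondecreasing, $\phi'+|\phi''|\le\Lambda\phi$, the integral $\iint ff_*(E+E_*)^m\phi(E+E_*)^2$ is bounded in time for every $m$, and $\cO=\{E_*\le E,\ |z|>(E+E_*)^{-q_0}\}$.
\end{itemize}
Then $\int f\phi$ is locally absolutely continuous in time, with derivative $\cQ(f,\phi)$. Whenever $D<\infty$,
\begin{equation}\label{near}
\Big|\cQ(f,\phi)-\iint_{\cO}ff_*|z|^\ga\cA\phi\Big|\le CD\int f\phi+C\int f\phi E^{-2},
\end{equation}
where $C$ depends only on $B$ and on $n$ or $\Lambda$. In case {\rm(b)} we also have
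\begin{equation}\label{far}
|z|^\ga\lesssim E^{\ga/2}E_*^{q-2}\quad\text{on }\cO .
\end{equation}
\end{lem}
\begin{proof}
In case (a), $\phi-E$ is bounded together with its first two derivatives in $v$, and $\int fE$ is conserved. Multiply $\phi-E$ in case (a), or $\phi$ in case (b), by a smooth cutoff at $|v|\sim R$. By \eqref{Delta}, the resulting test functions satisfy, uniformly in $R\ge1$,
\[
|\Delta\varphi|\lesssim\sqrt\xi\min\{|z|,|z|^2\}\qquad\text{or}\qquad|\Delta\varphi|\lesssim\sqrt\xi|z|^2(E+E_*)\phi(E+E_*),
\]
respectively. The first assertion follows from \eqref{CS} and dominated convergence.

Let $\mathcal N$ be the set $\{|z|\le1\}$ in case (a) and $\{|z|\le(E+E_*)^{-q_0}\}$ in case (b). It is invariant under collisions. Outside $\mathcal N$, restrict $\cQ$ to $\theta\ge\vep$, apply the pre-post change of variables, and let $\vep\to0$ using the second bound in \eqref{Delta}. By symmetry in $v,v_*$, the result is the integral over $\cO$ in \eqref{near}.

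On $\mathcal N$ we claim that $|z|^{\ga+4}[\phi]^2\lesssim\phi(E)\phi(E_*)/(EE_*)$. In case (a), $|\nabla_v^2\phi|\lesssim\chi_n(E/\rho)=\phi/E$, and all energies on the ball are comparable. In case (b), $|\nabla_v^2\phi|\lesssim E\phi$, the energies on the ball differ by at most $2$, and $|z|^{\ga+4}\le(EE_*)^{-2}$. This proves the claim. By \eqref{CS}, the contribution of $\mathcal N$ is at most $CD^{1/2}\int f\phi E^{-1}$, and $2D^{1/2}E^{-1}\le D+E^{-2}$ gives \eqref{near}.

If $E_*\le E/25$, then \eqref{far} follows from \eqref{sep}. Otherwise $|z|^\ga\le(2E)^{4q_0}\lesssim E^{-2}E_*^{q-2}$.
\end{proof}

We shall also use weights depending on a parameter which is $C^1$ in time, with the above bounds locally uniform and with $|\partial_t\phi|\lesssim\phi$. The same truncation gives $\frac d{dt}\int f\phi=\int f\partial_t\phi+\cQ(f,\phi)$.

\subsection{Weighted bounds for the collision operator}
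In this subsection $f$ is the value of an H-solution at a time when $D<\infty$. We start with the weights that grow like the energy.

\begin{lem}\label{linear}
Let $n\ge4$, $\rho\ge1$, $\phi=\phi_{n,\rho}$ and $\eta=\min\{1,2+\ga/2\}>0$. With constants depending only on $B$ and $n$,
\begin{align}
\cQ(f,\phi)&\le-c\rho^{\ga/2}\int f\phi\,\big(1-\chi_n(E/\rho)\big)+C\big(D+\rho^{\ga/2-\eta}\big)\int f\phi+C\rho^{-n},\label{linup}\\
\cQ(f,\phi)&\ge-CD\int f\phi-C\int f\phi E^{\ga/2}.\label{linlow}
\end{align}
\end{lem}
\begin{proof}
Write $x=E/\rho$ and $\chi=\chi_n$. We have $0\le\phi'\lesssim\chi(x)$ and $|\phi''|\lesssim\rho^{-1}\min\{x^{n-1},1\}$ on $[0,\infty)$. We estimate the integral over $\cO$ in \eqref{near}.

\step{Step 1: The region $E/25<E_*\le E$.} By \eqref{Delta} and $1<|z|\le2\sqrt E$,
\[
|z|^\ga|\cA\phi|\lesssim|z|^{\ga+2}\chi(x)\lesssim(1+E^{1+\ga/2})\phi/E .
\]
The mass of $f_*$ in this region is at most $100/E$. Hence the contribution is $O(\int f\phi E^{\ga/2-\eta})$. The last term of \eqref{near} obeys the same bound.

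\step{Step 2: The region $E_*\le E/25$.} Here $|z|^\ga\sim E^{\ga/2}$. Let $M=\sup_{[0,2E]}|\phi''|$ and
\[
J(y)=\phi\big((1-\xi)E+\xi y\big)+\phi\big(\xi E+(1-\xi)y\big)-\phi(E)-\phi(y),\qquad0\le y\le E .
\]
Expanding around the averages of $E'$ and $E'_*$, we get $|\overline{\Delta\phi}-J(E_*)|\le2\xi EE_*M$ from \eqref{Y}. Moreover
\[
J'(y)=\xi\big[\phi'((1-\xi)E+\xi y)-\phi'(y)\big]+(1-\xi)\big[\phi'(y+\xi(E-y))-\phi'(y)\big],
\]
so $|J'|\le2\xi EM$. Since $EM\lesssim\min\{x^n,x\}\le2\phi/\min\{E,\rho\}$, we obtain
\[
|\cA\phi+\mathfrak d|\lesssim\frac{E_*\,\phi(E)}{\min\{E,\rho\}},\qquad\mathfrak d(E):=-\int J(0)\,\nu(d\xi).
\]
As $\chi$ increases, $\xi E(\chi(x)-\chi(\xi x))\le-J(0)\lesssim\xi\phi(E)$. If $\xi\le\frac12\min\{1,1/x\}$, then $\chi(\xi x)\le\frac12\chi(x)$. Therefore $\phi\min\{1,x^{-2}\}\lesssim\mathfrak d\lesssim\phi$.

\step{Step 3: Conclusion.} The bound \eqref{linlow} is now clear. For $E\ge200$ the region of Step 2 carries at least half the mass of $f_*$, so
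\[
\cQ(f,\phi)\le CD\int f\phi+\int f\phi E^{\ga/2}\Big(-2c\,\mathbf 1_{E\ge200}\min\{1,x^{-2}\}+C\min\{E,\rho\}^{-\eta}\Big).
\]
Fix $E_1\ge200$ with $CE_1^{-\eta}\le c$. On $\{E\le E_1\}$ we have $\phi\lesssim\rho^{-n}$. On $\{E_1<E\le\rho\}$ the error is absorbed by half of the damping. On $\{E>\rho\}$ the error is at most $C\rho^{\ga/2-\eta}f\phi$. Finally, $E^{\ga/2}\min\{1,x^{-2}\}\ge\rho^{\ga/2}\min\{1,x^{-4}\}\ge\rho^{\ga/2}(1-\chi(x))$. This proves \eqref{linup}.
\end{proof}

We turn to rapidly growing weights. Let $\phi$ be of type (b) and {\it log-concave}, and put
\[
\kappa=\frac{\phi'}\phi,\qquad P(E)=E\kappa(E),\qquad\mathfrak r(E)=\sup_{1\le y\le3E/4}\big(E\kappa(y)\big)^2\phi(y).
\]
Then $\kappa$ is nonincreasing, $\phi''\le\kappa^2\phi$, and $\phi(y)\le\phi(E)e^{\kappa(E)(y-E)}$ for all $y\ge1$. In particular
\begin{equation}\label{34}
\phi(3E/4)\le e^{-P(E)/4}\phi(E).
\end{equation}

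\begin{lem}\label{pointwise}
There are $\vep_0,c_1>0$ depending only on $B$, and $C$ depending also on $\Lambda$, such that for $E_*\le E$:
\begin{enumerate}
\item[(i)] $\cA\phi\le C(EE_*)^s\phi(E+E_*)$.
\item[(ii)] If $E_*\le E/25$, $P=P(E)\ge2$ and $\mathfrak r(E)\le\vep_0\phi(E)$, then $\cA\phi\le C(PE_*)^s\phi(E+E_*)$. If in addition $\kappa(E)E_*\le\frac14$, then $\cA\phi\le-c_1P^s\phi(E)$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{Y}, $|\overline Y|\le\xi E$ and $\overline{Y^2}\le\xi^2E^2+2\xi EE_*$. If $\xi EE_*\le1$, Taylor's formula gives $\overline{\Delta\phi}\le C\xi EE_*\phi(E+E_*)$. In all cases $\Delta\phi\le2\phi(E+E_*)$. Now (i) follows from \eqref{ks}.

For (ii), we treat the two particles separately. Write $\kappa=\kappa(E)$. Log-concavity and $\overline{e^{u\cos\alpha}}\le e^{u^2/4}$ give
\begin{equation}\label{fast}
\overline{\phi(E')}\le\phi(E)\,\overline{e^{\kappa Y}}\le\phi(E)\exp\Big(-P\xi\Big(1-\frac{E_*}E-\kappa E_*\Big)\Big).
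\end{equation}
For the slow particle, $E'_*\le(\frac1{25}+\frac12+\frac15)E\le\frac34E$, $\overline{Y^2}\le\xi E^2$ and $E\kappa(E_*)\ge P\ge2$. Hence
\begin{equation}\label{slow}
\overline{\phi(E'_*)}-\phi(E_*)\le\xi E\kappa(E_*)\phi(E_*)+\tfrac12\xi\,\mathfrak r(E)\le\xi\,\mathfrak r(E)\le\vep_0\xi\phi(E).
\end{equation}
Since $\kappa\le\Lambda$ and $\phi(E')\le\phi(E+E_*)$, \eqref{fast} implies $\overline{\phi(E')}-\phi(E)\le C\min\{1,PE_*\xi\}\phi(E+E_*)$. With \eqref{slow} and \eqref{ks}, this gives the first bound. If $\kappa E_*\le\frac14$, then $\overline{\Delta\phi}\le(e^{-P\xi/2}-1+\vep_0\xi)\phi(E)$. For small $\vep_0$, the second bound follows from \eqref{ks}.
\end{proof}

\begin{thm}\label{povzner}
For each $\Lambda\ge1$ there are $L,c,C>0$, depending only on $B$ and $\Lambda$, with the following property. Let $\phi$ be log-concave and of type {\rm(b)}. Let $W\ge0$ be a weight with $\int fE^{q+1}W\le\Lambda$. Let $E_1\ge25L$, and suppose that for all $E\ge E_1$ and $1\le y\le E$,
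\begin{equation}\label{hyp}
\kappa(E)\le\frac1{4L},\qquad P(E)\ge2,\qquad\mathfrak r(E)\le\vep_0\phi(E),\qquad\phi(E+y)\le\Lambda\phi(E)W(y).
\end{equation}
Then
\[
\cQ(f,\phi)\le-c\int f\phi\,E^{\ga/2}P^s+CD\int f\phi+C\mathcal R,
\]
where
\[
\mathcal R=\int_{E\le E_1}f\phi\,E^{\ga/2+s}+\iint_{E_*\le E\le E_1}ff_*E^{\ga/2+s}E_*^q\,\phi(E+E_*).
\]
\end{thm}
\begin{proof}
We use \eqref{near} and take $L\ge8$. By \eqref{far} and Lemma \ref{pointwise}(i), the part of $\cO$ where $E\le E_1$ contributes at most $C\mathcal R$.

Let $E>E_1$. The pairs with $E_*\le L$ lie in $\cO$ by \eqref{sep}, and they carry at least half the mass of $f_*$. The last bound of Lemma \ref{pointwise} applies to them. For the other pairs in $\cO$, use \eqref{far} together with Lemma \ref{pointwise}(ii) if $E_*\le E/25$, and with Lemma \ref{pointwise}(i) otherwise. In both cases $|z|^\ga\cA\phi\le CE^{\ga/2}P^s\phi(E)E_*^qW(E_*)$. Since $\int_{E_*>L}f_*E_*^qW(E_*)\le\Lambda/L$,
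\[
\int\mathbf 1_{\cO}\,f_*|z|^\ga\cA\phi\,dv_*\le\Big(-3c+\frac CL\Big)E^{\ga/2}P^s\phi(E),
\]
with $c,C$ independent of $L$. Choose $L$ so large that $C/L\le c$, and that the factor $CE^{-2}$ in \eqref{near} is at most $cE^{\ga/2}$ for $E\ge25L$. On $\{E\le E_1\}$, both $f\phi E^{-2}$ and $f\phi E^{\ga/2}P^s$ are controlled by the first term of $\mathcal R$, because $P\le\Lambda E$.
\end{proof}

\subsection{Lower bounds for the entropy production}
In this subsection $f\in\cF$ is arbitrary, and constants may depend on $B$ and $H_0$. Put $\sm=\sqrt\mu$ and $h=\sqrt f-\sm$. We use the elementary inequalities $h^2\le f+\mu$, $f\le2\mu+2h^2$, $\|h\|_{L^2}^2\le H$, and
\begin{equation}\label{young}
\int fu\le H+\int\mu(e^u-1)\qquad(u\ge0).
\end{equation}
The expansion of $\sqrt f$ in the next lemma is borrowed from the theory of hydrodynamic limits \cite{GSR}. The weight $\vv^{\ga+2s}$ is that of the linearized theory \cite{MS,GS}.

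\begin{lem}\label{hell}
We have $\int h^2\vv^{\ga+2s}\lesssim D+H^{3/2}$.
\end{lem}
\begin{proof}
\step{Step 1: The energy of $h$.} By \eqref{young} with $u=\frac14E\mathbf 1_{E>r}$, we have $\int Eh^2\le(r+4)H+Ce^{-r/8}$ for all $r>0$. Taking $r=H^{-1/4}$ gives $\int Eh^2\lesssim H^{3/4}$.

\step{Step 2: The weight $\vv^\ga$.} We use the operator $S$ and the norm $\|\cdot\|$ of Lemma \ref{tools}(ii). For $L\ge1$ let
\[
w=\Big(1+\frac{|v|^2}L\Big)^{\ga/4},\qquad\tilde w=\Big(1+\frac{|v|^2+|v_*|^2}L\Big)^{\ga/4},\qquad u=wh .
\]
The function $\tilde w$ is invariant under collisions. Since $|\ga|<4$, we have $0\le1-\tilde w/w\le|v_*|^2/L$ and $0\le1/w-1\le|v|^2/L$. Each of the four terms of $Su-\tilde wSh$ has the same norm as $\sm_*u(1-\tilde w/w)$. Thus, for $\varphi\in\{1,v_1,v_2,v_3,|v|^2\}$,
\[
\|Su-\tilde wSh\|+\Big|\int(u-h)\sm\varphi\Big|\le\frac CL\|u\|_{L^2}.
\]
By \eqref{norm}, $2\int h\sm\varphi=-\int h^2\varphi$. Fixing $L$ large, we deduce from Lemma \ref{tools}(ii) that $\|u\|_{L^2}\lesssim\|\tilde wSh\|+\int Eh^2$. On the other hand,
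\[
Sh=\big(\sqrt{f'f'_*}-\sqrt{ff_*}\big)-(h'h'_*-hh_*),
\]
and $\tilde w^2\lesssim\min\{1,B\}$ for $\theta\le\pi/2$. So $\|\tilde wSh\|^2\lesssim D+\|h\|_{L^2}^4$ by \eqref{Dsq}. With Step 1,
\begin{equation}\label{gam}
\int h^2\vv^\ga\lesssim D+H^{3/2}.
\end{equation}

\step{Step 3: The gain $\vv^{2s}$.} The quantity $I=\int h^2\vv^{\ga+2s}$ is finite, since $\ga+2s<2$. We start from the identity
\begin{equation}\label{ident}
h\sqrt{f_*}=\big(\sqrt{ff_*}-\sqrt{f'f'_*}\big)+h'\sqrt{f'_*}+\sm'h'_*-\sm h_* .
\end{equation}
For $K\ge6$, let $\Omega$ be the set of collisions with $|v_*|\le3$, $|z|\ge20K$ and $K\le|v'-v|\le2K$. The pre-post change of variables preserves the last two conditions, and maps $\Omega$ into $\{K/2\le|v_*|\le3K\}$. On both sets $|z|\sim\vv$, and
\[
\int\mathbf 1_{K\le|v'-v|\le2K}\,B\,d\sigma\sim K^{-2s}\vv^{\ga+2s},
\]
with constants independent of $K$. Also $\int_{|v_*|\le3}f_*\ge\frac23$ and $\int_{|v_*|\ge K/2}f_*\le12K^{-2}$. Square \eqref{ident}, integrate against $B$ over $\Omega$, and change variables in the two terms containing $h'$ and $h'_*$. This gives
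\[
\int_{|v|\ge21K}h^2\vv^{\ga+2s}\le CK^{2s}D+CK^{-2}I+C\int_{|v|\le3K}h^2 .
\]
Fix $K$ with $CK^{-2}\le\frac12$, and use \eqref{gam} on $\{|v|\le21K\}$.
\end{proof}

The next lemma bounds the logarithm in $H$. Its proof compares a large value of $f$ with its neighbors, in the spirit of \cite{CS}.

\begin{lem}\label{logs}
For every $\lambda>0$ with $\lambda\ge\|h\|_{L^2}^2$,
\[
H\lesssim D+\int h^2\Big(1+\log E+\log_+\frac\lambda\mu\Big).
\]
In particular, the choice $\lambda=2$ gives $H\lesssim D+\int Eh^2$.
\end{lem}
\begin{proof}
Let $A=3+\frac{3|\ga|}{2s}$, let $K\ge4$ be large, and put $U=\{f>K\mu,\ f>K\lambda\vv^A\}$. For $v\in U$ let $\delta=\frac12(K\lambda/f(v))^{1/3}\le\frac1{2\vv}$, and apply Lemma \ref{good} with $u=h^2$. For the collisions it provides, $|v'_*|\le3+\delta|z|\le5$. Hence $\mu'=\mu\mu_*/\mu'_*\le e^{13}\mu$, and $h'^2\le8C_0f/K$. For $K$ large,
\[
f'f'_*\le2C_0(e^{13}+8C_0)f/K\le\tfrac12c_0f\le\tfrac12ff_* .
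\]
Thus $(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\gtrsim f$ on these collisions. By \eqref{Blow} and $2sA/3\ge|\ga|$,
\[
D\gtrsim\int_Uf\vv^\ga\delta^{-2s}\ge\int_Uf\Big(\frac f{K\lambda\vv^A}\Big)^{2s/3}\gtrsim\int_Uf\log\frac f{K\lambda\vv^A}.
\]
Where $f\le K\mu$, the integrand of $H$ is at most $Ch^2$. Where $f>K\mu$, we have $f\le4h^2$, and the integrand is at most
\[
f\log\frac f\mu\le f\log_+\frac f{K\lambda\vv^A}+4h^2\Big(\log(K\vv^A)+\log_+\frac\lambda\mu\Big).\qedhere
\]
\end{proof}

\begin{col}\label{dich}
Let $N\ge4$, $A\ge1$ and $\Theta\ge0$. Suppose that $f\in\cF$ satisfies
\begin{equation}\label{tailhyp}
\int_{E>r}Ef\le A(\Theta+r^{-6N})\qquad\text{for all }r\ge1 .
\end{equation}
Then $H\le C_1\Theta$ or $H^{1+1/N}\le C_1D$, where $C_1$ depends only on $B,H_0,N,A$.
\end{col}
\begin{proof}
For $E\le r$ we have $E\le r^3\vv^{\ga+2s}$. So Lemmas \ref{hell} and \ref{logs} give
\[
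H\lesssim D+\int Eh^2\lesssim r^3(D+H^{3/2})+\Theta+r^{-6N}.
\]
If $0<H\le1$, take $r=H^{-1/(3N)}$ to get $H\lesssim H^{-1/N}D+H^{5/4}+\Theta$. This proves the alternative when $H\le H_1$, for some small $H_1>0$.

As $H\le H_0$, it remains to bound $D+\Theta$ from below when $H\ge H_1$. Suppose that $g_j\in\cF$ satisfy \eqref{tailhyp} with $\Theta_j\to0$, that $D(g_j)\to0$, and that $H(g_j)\ge H_1$. By Lemma \ref{compact}, a subsequence converges to some $g$ in $L^1$ and a.e., and $\int g_j\log g_j\to\int g\log g$. By \eqref{tailhyp}, $g$ satisfies \eqref{norm}. By \eqref{Dsq} and Fatou's lemma, $g'g'_*=gg_*$ a.e.\ for $\theta\le\pi/2$, and hence for all angles by the symmetry $\sigma\mapsto-\sigma$. Lemma \ref{tools}(iv) gives $g=\mu$. Thus $H(g_j)\to0$, a contradiction.
\end{proof}

\section{Uniform propagation of moments and sharp relaxation rates}
Let $f$ be an H-solution with datum $f_0$. Since $\int_0^\infty D\,dt\le H_0$, a term $CD\int f\phi$ costs only a constant factor in Gronwall's lemma.

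\subsection{Preliminaries}
Let $\mathsf H(t)$ be the infimum of $H(f(t_1))$ over the times $t_1\le t$ from which \eqref{ent} holds. Then $H(f(t))\le\mathsf H(t)$ for all $t$, with equality at all such starting times, hence almost everywhere. It also follows from \eqref{ent} that $\mathsf H(t)+\int_0^tD$ is nonincreasing. In particular $\mathsf H'\le-D$ a.e.

Given $T\ge0$, $r\ge1$ and $\vep\in(0,1]$, define the backward scale
\begin{equation}\label{rho}
\rho(t)=\big(r^{|\ga|/2}+\vep(T-t)\big)^{2/|\ga|},\qquad0\le t\le T .
\end{equation}
A direct computation gives, for $m>0$,
\begin{equation}\label{rho2}
\partial_t\big[\chi_n(E/\rho)\big]=\frac{2n\vep}{|\ga|}\rho^{\ga/2}\chi_n(1-\chi_n),\qquad\int_0^T\rho^{\ga/2-m}dt\le\frac{|\ga|}{2\vep m}\,r^{-m}.
\end{equation}
Since $\ga/2>-2$, this includes $\int_0^T\rho^{-n}dt\le C\vep^{-1}r^{2-n}$.

\begin{prop}\label{tail}
Let $n\ge4$, $r\ge1$, $T\ge0$ and $r_T=\max\{r,(1+T)^{2/|\ga|}\}$. Then
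\[
\int f(T)\phi_{n,r}\le C\int f_0\,\phi_{n,r_T}+Cr^{2-n},\qquad C=C_{B,H_0,n}.
\]
\end{prop}
\begin{proof}
Let $y(t)=\int f(t)\phi_{n,\rho(t)}$. Fix $\vep$ so small that the time derivative of the weight, given by \eqref{rho2}, is absorbed by the first term of \eqref{linup}. Then
\[
y'\le C(D+\rho^{\ga/2-\eta})y+C\rho^{-n}.
\]
By Gronwall's lemma and \eqref{rho2}, $y(T)\le Cy(0)+Cr^{2-n}$. Finally, $\rho(T)=r$ and $\rho(0)\ge\vep^{2/|\ga|}r_T$.
\end{proof}

\subsection{Proof of Theorem \ref{main}: Finite energy and polynomial moments}\ \par
\step{Step 1: Proof of {\rm(i)(1)}.} Choose $n\ge4$ with $n>k/2+1$. Then $\int_1^\infty r^{k/2-2}\phi_{n,r}(E)\,dr\sim E^{k/2}$ for $E\ge1$. Multiply Proposition \ref{tail} by $r^{k/2-2}$, use $\phi_{n,r_T}\le\phi_{n,r}$, and integrate over $r\ge1$. This gives $\|f(T)\|_{L^1_k}\lesssim\|f_0\|_{L^1_k}+1\lesssim\|f_0\|_{L^1_k}$.

\step{Step 2: Proof of {\rm(i)(2)}.} We may assume that $N\ge4$ is an integer. Let $\Theta(t)$ be the integral in \eqref{algrate}. It is nonincreasing, $\Theta(t)\ge(1+t)^{-N}$, and $\Theta(t/2)\le2^N\Theta(t)$. Take $n=6N+2$, so that $2n/|\ga|\ge N$. Then
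\[
\chi_n(E/r_t)\le\min\Big\{1,\frac{\vv^{|\ga|}}{1+t}\Big\}^N\le2^N(1+t\vv^\ga)^{-N}.
\]
By Proposition \ref{tail}, $f(t)$ satisfies \eqref{tailhyp} with $\Theta=\Theta(t)$ and with $A$ independent of $t$.

If $\mathsf H(t)\le C_1\Theta(t/2)$, we are done. Otherwise $\mathsf H>C_1\Theta$ on $[t/2,t]$, and Corollary \ref{dich} gives $\mathsf H'\le-C_1^{-1}\mathsf H^{1+1/N}$ a.e.\ on this interval. The nondecreasing function $\mathsf H^{-1/N}$ therefore increases by at least $ct$ there. Together with $\mathsf H\le H_0$, this gives $\mathsf H(t)\lesssim(1+t)^{-N}\le\Theta(t)$, which proves \eqref{algrate}.

Dominated convergence shows that $\Theta(t)\to0$. If $N\ge(k-2)/|\ga|$, then $\Theta(t)\le t^{-(k-2)/|\ga|}\|f_0\|_{L^1_k}$.\qed

\subsection{Proof of Theorem \ref{main}: Two-sided bound for doubling tails}
Let $A$ be the doubling constant, and fix an integer $m\ge4$ with $2^m>A$. For $R\ge1$, a dyadic decomposition gives
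\begin{equation}\label{dyadic}
R^{-m}\le\int f_0E\min\{1,\vv/R\}^m\le\sum_{i\ge0}2^{-m(i-1)}\cT(2^{-i}R)\lesssim\cT(R).
\end{equation}
With \eqref{algrate} and $N=m/|\ga|$, this proves the upper bound in \eqref{twosided}.

For the lower bounds, fix $\rho\ge1$ and write $\cT_\rho=\cT(\sqrt\rho)$. By \eqref{dyadic}, $\rho^{-m}\lesssim\cT_\rho$. By Proposition \ref{tail} and \eqref{dyadic}, $\int f(t)\phi_{m+2,\rho}\lesssim\cT_\rho$ for all $t$. Let $\phi=\phi_{m+4,\rho}$ and $y=\int f\phi$. Since $\phi E^{\ga/2}\le2\rho^{\ga/2}\phi_{m+2,\rho}$, \eqref{linlow} gives
\[
y'\ge-CDy-C\rho^{\ga/2}\cT_\rho,\qquad y(0)\ge\tfrac12\cT_\rho .
\]
Hence $y(t)\ge(c-Ct\rho^{\ga/2})\cT_\rho$. Given $t\ge1$, choose $\rho=(C't)^{2/|\ga|}$ with $C'$ large. Then $y(t)\gtrsim\cT_\rho\sim\cT(t^{1/|\ga|})$.

Apply \eqref{young} with $u=\phi/4$. As $e^{\phi/4}-1\le\phi e^{E/4}$, we get
\[
H(f(t))\ge\tfrac14y(t)-C\rho^{-m-4}\gtrsim\cT_\rho\qquad\text{for large }t .
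\]
Next, $\phi\le2(E-r)_++(2r)^{m+5}\rho^{-m-4}$ for $r\ge1$. Since $f$ and $\mu$ have the same mass and energy,
\[
r\|f(t)-\mu\|_{L^1}\ge\int(\mu-f)\min\{E,r\}=\int(f-\mu)(E-r)_+\ge\tfrac12y(t)-Cr^{m+5}\rho^{-m-4}-Ce^{-r/4}.
\]
With $r=4(m+4)\log\rho$, the last two terms are $o(\cT_\rho)$. This proves (i)(3).\qed

\subsection{Proof of Theorem \ref{main}: Exponential moments}
Fix $p\ge q+1$ so large that $2(P+4)^2e^{-P/4}\le\vep_0$ for all $P\ge p$. By (i)(1), all polynomial moments are bounded in time. Let $K$ be the resulting bound for $\int fE^p$. For $j\in\mathbb N$ and $0<a\le\min\{1,a_0/2\}$, put
\[
W_j(E)=\big(1+aE^{\be/2}/j\big)^j,\qquad Z_j(t)=\int f(t)E^pW_j .
\]
The function $Z_j$ is continuous. Suppose that $Z_j\le4K$ on $[0,T]$.

We apply Theorem \ref{povzner} with $W=W_j$ and the log-concave weight $\phi=E^p\chi_4(E/\rho)W_j$, where $\rho\ge1$. Its local degree is
\[
P(E)=p+4\big(1-\chi_4(E/\rho)\big)+\frac\be2\,\frac{aE^{\be/2}}{1+aE^{\be/2}/j}.
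\]
Thus $p\le P\le p+4+aE$, $|P'|\le5$, and $P(y)\le P(E)+4$ for $y\le E$. The function $\log W_j$ is concave and vanishes at $0$, so it is subadditive. Hence $\phi(E+y)\le2^{p+4}\phi(E)W_j(y)$ for $y\le E$. We can therefore take $\Lambda$, and then $L$, depending only on $B,p,K$. Since $\phi(y)/y^2$ increases, \eqref{34} gives
\[
\mathfrak r(E)\le\tfrac{16}9(P+4)^2\phi(3E/4)\le\vep_0\phi(E).
\]
If $a\le1/(8L)$, then \eqref{hyp} holds with $E_1=25L(p+4)$, and $\mathcal R\lesssim\phi(2E_1)\lesssim\rho^{-4}$.

Now let $\rho=\rho(t)$ be given by \eqref{rho}. As $x^{|\ga|/2}\le1+x^4$, \eqref{rho2} gives $\partial_t\phi\le\frac{8\vep}{|\ga|}E^{\ga/2}\phi$. For small $\vep$ this is absorbed by the damping, and
\[
\frac d{dt}\int f\phi\le CD\int f\phi+C\rho^{-4}.
\]
Consequently
\[
\int_{E\ge r}f(T)E^pW_j\lesssim\int f_0E^pe^{\frac{a_0}2E^{\be/2}}(E/r)^4+r^{-2}\lesssim r^{-2},
\]
with constants independent of $a,j,r,T$. Fix $r$ so that the left side is at most $K$, and then decrease $a$ so that $e^{ar}\le2$. We obtain $Z_j(T)\le3K$. For $T=0$ this conclusion needs no assumption on $Z_j$. By continuity, $Z_j\le3K$ for all times. Letting $j\to\infty$ proves (ii)(1).\qed

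\subsection{Proof of Theorem \ref{main}: Stretched exponential and exponential rates}
Let $\be<2$. By (ii)(1), we can fix $a\in(0,1]$ with
\begin{equation}\label{3a}
\sup_{t\ge0}\int f(t)e^{3aE^{\be/2}}\le C .
\end{equation}
Choose a concave $\ell\in C^2(\R)$ with $\ell(x)=x$ for $x\le0$ and $\ell'(x)=\frac{a\be}2x^{\be/2-1}$ for $x\ge1$. For $x\ge0$ we have $x\lesssim e^{\ell(x)}\lesssim e^{ax^{\be/2}}$. For large $\tau$, define
\[
\psi_\tau(E)=e^{\ell(E-\tau)},\qquad X=\int f\psi_\tau,\qquad X_1=\int f\psi_\tau\vv^{\ga+\be s},
\]
\[
\zeta=\frac1\varrho-1=\frac{(-\ga-\be s)_+}\be,\qquad\lambda=\tau^{q+4+\zeta}e^{-\tau/2}.
\]
All constants below are independent of $\tau$.

\step{Step 1: Evolution of $X$.} We apply Theorem \ref{povzner} with $\phi=\psi_\tau$ and $W=e^\ell$. The integrability conditions follow from \eqref{3a}, which also gives $X\le C$. We have $\ell'(E)\le\kappa(E)=\ell'(E-\tau)\le1$. So $P\gtrsim E^{\be/2}$, and $\mathfrak r\le E^2e^{-P/4}\psi_\tau$ by \eqref{34}. By concavity, $\psi_\tau(E+y)\le\psi_\tau(E)W(y)$ for $E\ge\tau$. Since $\ell'\to0$ at infinity, \eqref{hyp} holds with $E_1=\tau+A$ for a large constant $A$.

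To bound $\mathcal R$, use $ff_*\le2h^2f_*+4\mu h_*^2+4\mu\mu_*$. For $E_*\le E\le E_1$ we have $\psi_\tau(E+E_*)\le e^AW(E_*)\le e^AW(E)$. By \eqref{3a}, the term $h^2f_*$ contributes at most $C\int h^2\vv^{\ga+2s}$. So does the term $\mu h_*^2$, because $\int_{E\ge E_*}\mu E^{q+1}W\,dv\lesssim E_*^{-2}$. Since $e^{\ell(x)-x/2}\lesssim e^{-|x|/4}$ on $\R$, the term $\mu\mu_*$ contributes at most
\[
C\int_0^\infty y^{q+3}e^{-y/2+\ell(y-\tau)}dy\lesssim\tau^{q+3}e^{-\tau/2}=\tau^{-1-\zeta}\lambda .
\]
In the same way,
\begin{equation}\label{mupsi}
\int\mu E\psi_\tau\lesssim\tau^{-1-\zeta}\lambda .
\end{equation}
The single integral in $\mathcal R$ is handled by $f\le2h^2+2\mu$, \eqref{mupsi}, and $\psi_\tau\le e^A$ on $\{E\le E_1\}$.

Let $\tau=\tau(t)$ be $C^1$ and nondecreasing, so that $\partial_t\psi_\tau\le0$. With Lemma \ref{hell}, we conclude that for some $C_2\ge1$,
\begin{equation}\label{dX}
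X'\le-cX_1+C_2\big(D+H^{3/2}+\tau^{-1-\zeta}\lambda\big).
\end{equation}

\step{Step 2: A coercivity estimate.} We claim that if $\tau$ is large and $H\le2\lambda$, then
\begin{equation}\label{coer}
H+X\lesssim\tau^\zeta(D+X_1)+\lambda/\tau .
\end{equation}
The function $\log_+(2\lambda/\mu)$ vanishes for $E\le\tau/2$. Elsewhere it is at most $C(1+\log E)+(E-\tau)_+$, and $(E-\tau)_+\lesssim\psi_\tau$. Lemma \ref{logs}, with $2\lambda$ in place of $\lambda$, and \eqref{mupsi} give
\[
H\lesssim D+\int h^2(1+\log E)+X+\lambda/\tau .
\]
By \eqref{3a}, the region $aE^{\be/2}>\tau$ contributes at most $Ce^{-\tau}$ to the last integral and to $X$. In the complementary region, $1\lesssim\tau^\zeta\vv^{\ga+\be s}$. Because $\be<2$, we also have there
\[
1+\log E\lesssim\vv^{(2-\be)s}\lesssim\tau^\zeta\vv^{\ga+2s}.
\]
Lemma \ref{hell} and $\tau^\zeta\lambda^{3/2}\lesssim\lambda/\tau$ now give \eqref{coer}.

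\step{Step 3: Comparison.} Put $\mathcal L=\mathsf H+X/(2C_2)$. By \eqref{dX} and \eqref{coer}, at almost every time when $\mathcal L\le2\lambda$,
\[
\mathcal L'\le-c(D+X_1)+C\tau^{-1-\zeta}\lambda\le\tau^{-\zeta}\big(-c_3\mathcal L+C_3\lambda/\tau\big).
\]
Fix a large $\tau_0\ge2C_3/c_3$ with $\int\mu\psi_{\tau_0}\le\frac12\lambda(\tau_0)$. By \eqref{3a}, $\int|f-\mu|\psi_{\tau_0}\lesssim\|f-\mu\|_{L^1}^{1/2}$. Hence (i)(2) provides a time $t_0$, depending only on the stated parameters, at which $\mathcal L\le\lambda$ for $\tau=\tau_0$. For $t\ge t_0$ define $\tau$ by
\[
\tau'=c_3\tau^{-\zeta},\qquad\tau(t_0)=\tau_0 .
\]
Then $\frac d{dt}\lambda\ge-\frac{c_3}2\tau^{-\zeta}\lambda$. So $u=\mathcal L-\lambda$ satisfies $u'\le0$ a.e.\ on $\{0<u<\lambda\}$.

The function $u$ is the sum of a nonincreasing function and a locally absolutely continuous one. Suppose that $u(t_2)>0$ for some $t_2>t_0$, and let $t_1=\sup\{t\in[t_0,t_2]:u(t)\le0\}$. As $u$ has no upward jumps, $u(t_1)\le0$, and $0<u<\lambda$ on some interval $(t_1,t_3]$. Then $u(t_3)\le u(t_1)+\int_{t_1}^{t_3}u'\le0$, a contradiction. Therefore $H(f(t))\le\lambda\lesssim e^{-\tau/4}$ for $t\ge t_0$. Since $\tau(t)\gtrsim(t-t_0)^\varrho$, this proves (ii)(2).\qed

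\subsection{Proof of Theorem \ref{main}: Sharpness of the exponent $\varrho$}
Let $k$ be large, $\phi=(E+k)^k$ and $Z=\int f\phi$. This weight is convex and of type (b) with $\Lambda=2$. For $E_*\le E$, Jensen's inequality and \eqref{Y} give
\[
\overline{\phi(E'_*)}\ge\phi(E_*),\qquad\overline{\phi(E')}\ge\phi((1-\xi)E)\ge(1-\xi)^k\phi(E).
\]
By \eqref{ks}, $\cA\phi\ge-Ck^s\phi(E)$. We use \eqref{near}, \eqref{far} and the uniform bound on $\int f_*E_*^{q-2}$ to obtain
\[
Z'\ge-CDZ-C_4k^s\int f\phi E^{\ga/2},
\]
with constants independent of $k$.

Put $R=k^{2/\be}$ and $\vep=e^{-A-3}$. The assumption on the tail gives $Z(0)\ge(e^{-A}R)^k$. Since $k=o(R)$, splitting at $E=\vep R$ gives
\[
\int f\phi E^{\ga/2}\le(\vep R)^{\ga/2}Z+(e^{-A-2}R)^k .
\]
Given a large $t$, choose $k$ so that $C_4k^s(\vep R)^{\ga/2}t=k$. Then $t\sim k^{1-s+|\ga|/\be}$, which means $k\sim t^\varrho$ because $\ga+\be s\le0$. By Gronwall's lemma,
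\[
Z(t)\ge ce^{-k}Z(0)-C_4k^st\,(e^{-A-2}R)^k\ge\tfrac c2(e^{-A-1}R)^k .
\]
The quantity $\int\mu\phi\le(Ck)^k$ is negligible in comparison. By \eqref{3a}, $\int(f+\mu)\phi^2\le(CR)^{2k}$. The Cauchy--Schwarz inequality gives
\[
\tfrac c4(e^{-A-1}R)^k\le\int(f(t)-\mu)\phi\le(CR)^k\|f(t)-\mu\|_{L^1}^{1/2}.
\]
Hence $\|f(t)-\mu\|_{L^1}\ge e^{-Ck}$, which is (ii)(3).\qed

\section{Appendix: Toolbox and construction of solutions}

\subsection{Toolbox}
We first state the published results that we use. For $0<\delta\le\frac12$, let $\pi_\delta(d\sigma)$ be the uniform probability measure on $\{\delta\le\theta\le2\delta\}$.

\begin{lem}\label{tools}\
\begin{enumerate}
\item[(i)] {\rm(\cite{V2,ADVW})} The pre-post change of variables $(v,v_*,\sigma)\mapsto(v',v'_*,z/|z|)$ is a measure-preserving involution which preserves $|z|$ and $\theta$. For fixed $v$ and $u\ge0$,
\[
\iint u(v')\,\pi_\delta(d\sigma)dv_*=\|u\|_{L^1}\!\int\frac{\pi_\delta(d\sigma)}{\sin^3(\theta/2)},\qquad
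\iint u(v'_*)\,\pi_\delta(d\sigma)dv_*=\|u\|_{L^1}\!\int\frac{\pi_\delta(d\sigma)}{\cos^3(\theta/2)}.
\]
\item[(ii)] {\rm(Spectral gap for the constant kernel, \cite{WU}; see also \cite{BM})} Let $\sm=\sqrt\mu$ and $Su=\sm'u'_*+\sm'_*u'-\sm u_*-\sm_*u$. Let $\|\cdot\|$ be the norm of $L^2(\mathbf 1_{\theta\le\pi/2}\,d\sigma dv_*dv)$. Then for $u\in L^2(\R^3)$,
\[
\|u\|_{L^2}\lesssim\|Su\|+\sum_{\varphi\in\{1,v_1,v_2,v_3,|v|^2\}}\Big|\int u\,\sm\,\varphi\Big| .
\]
The restriction to $\theta\le\pi/2$ is harmless, since $Su$ is even in $\sigma$.
\item[(iii)] {\rm(\cite{BD})} If $\Phi$ is bounded and radial, then $Q^+_\delta(u)=\iint\Phi(z)u'u'_*\,\pi_\delta(d\sigma)dv_*$ satisfies $\|\nabla Q_\delta^+(u)\|_{L^2}\le C_{\delta,\Phi}\|u\|_{L^2_1}^2$.
\item[(iv)] {\rm(\cite[Chapter 1]{V2})} If $g\ge0$ satisfies \eqref{norm} and $g'g'_*=gg_*$ a.e., then $g=\mu$.
\item[(v)] {\rm(\cite{A}; see also \cite{V2,CCL})} For a bounded kernel and $f_0\in\cF$, \eqref{eq} has a unique solution in $C^1([0,\infty);L^1_2)$. It is nonnegative and satisfies \eqref{norm} and \eqref{ent} at all times.
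\end{enumerate}
\end{lem}

Statement (v) remains true if only $\int B\,d\sigma$ is bounded. Indeed, the operators with kernels $\min\{B,N\}$ are then uniformly bounded bilinear maps on $L^1_2$, and they converge strongly as $N\to\infty$. So the solutions converge in $L^1_2$, locally uniformly in time. Fatou's lemma gives \eqref{ent} for $t_1=0$, and uniqueness gives it for every $t_1$.

\subsection{Good collisions and compactness}
By $\mathbf{(A2)}$ and $\ga<0$,
\begin{equation}\label{Blow}
B\,d\sigma\gtrsim|z|^\ga\delta^{-2s}\pi_\delta(d\sigma),\qquad\text{and}\quad|z|^\ga\gtrsim\vv^\ga\ \text{ if }|v_*|\le3 .
\end{equation}

\begin{lem}\label{good}
There are $c_0\in(0,1)$ and $C_0\ge1$, depending only on $H_0$, such that for $f\in\cF$ and $v\in\R^3$ the set
\[
G_v=\{v_*:\ |v_*|\le3,\ |v-v_*|\ge c_0,\ f_*\ge c_0\}
\]
has measure at least $c_0$. Moreover, for $0\le u\in L^1$ and $0<\delta\le\frac12$, the pairs $(v_*,\sigma)$ with
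\[
v_*\in G_v,\qquad u(v')\le C_0\delta^{-3}\|u\|_{L^1},\qquad f(v'_*)\le C_0
\]
have measure at least $c_0/2$ for $\pi_\delta(d\sigma)dv_*$.
\end{lem}
\begin{proof}
The integral $\int f\log_+f$ is bounded on $\cF$, so $\cF$ is uniformly integrable. Also $\int_{|v_*|\le3}f_*\ge\frac23$. For small $c_0$, the set $G_v$ therefore carries mass at least $\frac13$, and so has measure at least $c_0$. The second assertion follows from Lemma \ref{tools}(i) and Chebyshev's inequality.
\end{proof}

Let $B_j=B\,\mathbf 1_{\{|z|^\ga\theta^{-2s}\le j\}}$, and let $D_j\le D$ be the corresponding entropy production. Note that $\int B_j\,d\sigma\lesssim j$. The first step below follows an idea of Lions \cite{L}.

\begin{lem}\label{compact}
Let $g_j\in\cF$ satisfy $\sup_jD_j(g_j)<\infty$, where $j$ runs through an infinite subset of $\mathbb N$. Then along a subsequence, $g_j\to g$ in $L^1$ and a.e., and $\int g_j\log g_j\to\int g\log g$.
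\end{lem}
\begin{proof}
\step{Step 1: Strong convergence.} Let $u_j=\sqrt{g_j}$ and $\Phi(z)=e^{-|z|}\mathbf 1_{|z|\ge c_0}$. For $j\ge c_0^\ga\delta^{-2s}$, we have $B_j=B$ on the support of $\Phi\pi_\delta$. The Cauchy--Schwarz inequality, \eqref{Blow} and \eqref{Dsq} give
\[
\|Q_\delta^+(u_j)-u_j\,(\Phi*u_j)\|_{L^2}^2\lesssim\delta^{2s}D_j(g_j).
\]
For fixed $\delta$, the sequence $Q^+_\delta(u_j)$ is bounded in $H^1$, by this estimate and Lemma \ref{tools}(iii). As $\delta$ is arbitrary, $u_j(\Phi*u_j)$ is precompact in $L^2_{loc}$. The functions $\Phi*u_j$ are bounded and equicontinuous, and $\Phi*u_j\gtrsim e^{-|v|}$ by Lemma \ref{good}. Hence $u_j$ is precompact in $L^2_{loc}$. By the energy bound, a subsequence of $g_j$ converges in $L^1_1$ and a.e.

\step{Step 2: Convergence of the entropy.} Fix $M\ge4$, and put
\[
\delta(v)=(\vv^\ga/M)^{1/(2s)},\qquad T_M(v)=\big(2C_0^2\delta(v)^{-3}/c_0\big)^2 .
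\]
Suppose $g_j(v)\ge T_M(v)$, and apply Lemma \ref{good} with $f=u=g_j$. On the collisions it provides, $|z|\gtrsim\vv$, so $B_j=B$ once $j\ge CM$. On them we also have
\[
g_j(v')g_j(v'_*)\le\tfrac12c_0\,g_j(v)^{1/2},\qquad g_j(v)g_j(v_*)\ge c_0\,g_j(v).
\]
By \eqref{Blow}, $D_j(g_j)\gtrsim M\int_{g_j\ge T_M}g_j\log g_j$ for $j\ge CM$. Where $g_j<T_M$, we have $|g_j\log g_j|\le C_M\vv g_j+Ce^{-\vv/2}$, and the right side converges in $L^1$. As $M$ is arbitrary, Vitali's theorem applies.
\end{proof}

\subsection{Proof of Theorem \ref{main}: Existence}
We follow \cite{V1}, with the truncation $B_j$. Let $f^j$ be the solution with kernel $B_j$ and datum $f_0$. For $\varphi\in C_c^2$, \eqref{Delta} and \eqref{CS} show that $\int f^j\varphi$ is H\"older continuous in time, uniformly in $j$. By the Dunford--Pettis and Arzel\`a--Ascoli theorems, a subsequence satisfies $f^j(t)\rightharpoonup f(t)$ in $L^1$ for every $t$, and $f$ is weakly continuous. Then $f^jf^j_*\rightharpoonup ff_*$ in $L^1(\R^6)$. By convexity and monotone convergence,
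\begin{equation}\label{lsc}
H(f(t))\le\liminf_jH(f^j(t)),\qquad D(f(t))\le\liminf_jD_j(f^j(t)).
\end{equation}

For fixed $k$, the part of the weak formulation coming from $B_k$ is $\frac12\iint f^jf^j_*\int B_k\Delta\varphi\,d\sigma$, which passes to the limit. By \eqref{Delta} and \eqref{CS}, the remaining part is at most $C_\varphi\vep_kD_j(f^j)^{1/2}$, and similarly for $f$, where
\[
\vep_k^2=\sup_z\ \min\{1,|z|^4\}\int(B-B_k)\,\xi\,d\sigma .
\]
Since $|z|^\ga\min\{1,|z|^4\}$ vanishes at $0$ and at infinity, $\vep_k\to0$. So $f$ satisfies the weak formulation.

Mass and momentum pass to the limit by the energy bound. For the energy, test with $\varphi_R=|v|^2\omega(v/R)$, where $\omega\in C_c^\infty$ equals $1$ on the unit ball. The Hessians of $\varphi_R$ are uniformly bounded, and $\Delta\varphi_R=0$ when $|v|^2+|v_*|^2\le R^2$. We use \eqref{CS} on $\{|z|\le1\}$, and the averaged form with $|z|^\ga|\cA\varphi_R|\lesssim|z|^2$ on $\{|z|>1\}$. Dominated convergence gives $\int_0^T\cQ(f,\varphi_R)dt\to0$. Hence $f(t)\in\cF$ for all $t$.

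It remains to prove \eqref{ent}. For $t_1=0$ it follows from \eqref{lsc} and Fatou's lemma. For almost every $t_1$, Fatou's lemma also gives $\liminf_jD_j(f^j(t_1))<\infty$. By Lemma \ref{compact} and \eqref{norm}, $H(f^j(t_1))\to H(f(t_1))$ along a subsequence depending on $t_1$. Passing to the limit along this subsequence in the entropy inequality for $f^j$ gives \eqref{ent}.\qed

\end{document}
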